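\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\HN}{{\mathcal H}_N}
\newcommand{\OPN}{\operatorname{Op}_N}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\dZ}[1]{\left\|#1\right\|_{\Z}}
\newcommand{\dO}[1]{\left\|#1\right\|_{\OO}}

\begin{document}

\title[Delocalization for every value of Planck's constant]
{Higher dimensional quantum cat maps:
Delocalization for every value of Planck's constant}
\author{Claude}
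\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a quantized automorphism of a torus of dimension at least four,
all of whose powers are irreducible, and let the inverse Planck constant $N$
tend to infinity through all integers. We prove that no eigenfunction, and no
superposition of eigenfunctions from a spectral window of length
$o(1/\log N)$, keeps a positive part of its mass in a slab of width
$N^{-\delta}$. We also prove that every state which starts in such a slab is
equidistributed at almost all times, in any time interval much longer than
$\log N$. There are no exceptional values of $N$, and no Hecke symmetry is
assumed. Both statements are false in dimension two. They follow from a new
theorem on small residues of linear recurrences.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
For a classically chaotic system one expects that quantum states cannot stay
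localized. Wave packets should spread out and remain spread out, and all
eigenfunctions should become equidistributed in the semiclassical limit. The
second property is Quantum Unique Ergodicity (QUE), conjectured for negatively
curved manifolds by Rudnick and Sarnak \cite{RS}. The main difficulty is that
semiclassical methods follow the evolution only for times of order
$|\log\hbar|$, and cannot tell whether a wave packet reassembles later.

For the quantized cat map of the two-dimensional torus \cite{HB} this really
happens. There are values of the inverse Planck constant $N$ for which the
period $\ord(A,N)$ of the map $A$ modulo $N$ is only of size $\log N$. Wave
packets then revive, and Faure, Nonnenmacher and De Bi\`evre \cite{FNB} used
the revivals to build eigenfunctions with half of their mass at a fixed point.
In higher dimension Kelmer \cite{Kelmer} found a second source of
localization, namely invariant rational isotropic subspaces. A typical matrix
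has no such subspace, and it is natural to ask whether it is free of
localization for \emph{every} $N$.

The known results for arbitrary eigenfunctions are of two kinds. Those valid
for all $N$ use times of order $\log N$. They limit the weight of periodic
orbits \cite{BDB2,FN}, bound the entropy from below \cite{Riviere}, or show
that the limit measures have full support \cite{DJ,Kim}. They leave room for a
fixed part of the mass to be as sharply localized as in \cite{FNB}. Results of
the second kind give equidistribution, but require the period to be long. This
gives QUE along a sequence of $N$ of density one, by Kurlberg and Rudnick
\cite{KR2} and Bourgain \cite{Bourgain} in dimension two, and by Kurlberg,
Ostafe, Rudnick and Shparlinski \cite{KORS} in higher dimension; see \cite{BS}
for powers of a fixed prime. The variance formula of Kurlberg, Rosenzweig and
Rudnick \cite{KRR} for matrix elements in short spectral windows also assumes a
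long period. More is known for joint eigenfunctions of several commuting
operators \cite{KR1,Kelmer,RW}.

Here we obtain results which hold for all $N$ and at arbitrarily late times.
They show that in dimension at least four, localization at any polynomial scale
does not persist. We state them after fixing the model.

\subsection{The quantum cat map}
Let $A\in\Sp(2g,\Z)$, with $A\equiv I \bmod 2$. It acts on row vectors and
preserves the form
$$\omega(m,n)=m_1\cdot n_2-m_2\cdot n_1,\qquad m,n\in\Z^g\times\Z^g .$$
Throughout the paper we assume that
\begin{equation}\label{hyp}
\text{$g\ge2$, and $\det(X-A^b)$ is irreducible over $\Q$ for every $b\ge1$.}
\end{equation}
This is the generic case, see \cite{Kim} and its appendix by Anderson and Lemke
Oliver. We do not need $A$ to be hyperbolic. All constants may depend on $A$.

For $N\ge1$ the space of states is $\HN=L^2((\Z/N\Z)^g)$. With
$e(z)=e^{2\pi iz}$, the translation operators are
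$$T_N(n)\psi(Q)=e\Big(\frac{n_1\cdot n_2}{2N}\Big)\,
e\Big(\frac{n_2\cdot Q}{N}\Big)\,\psi(Q+n_1),\qquad n\in\Z^{2g}.$$
A smooth function $f=\sum\widehat f(n)e(n\cdot x)$ on $\TT=\R^{2g}/\Z^{2g}$ is
quantized as $\OPN(f)=\sum\widehat f(n)T_N(n)$. The propagator $U=U_N(A)$ is a
unitary operator satisfying
\begin{equation}\label{egorov}
U^{-1}T_N(n)U=T_N(nA),
\end{equation}
see \cite{Kelmer,KORS}. We write its eigenvalues as $e(\theta_j)$ and call the
$\theta_j$ eigenphases.

For $0\ne k\in\Z^{2g}$ and $\Omega\subset\R/\Z$, let $\Pi_N(k,\Omega)$ be the
spectral projection of $T_N(k)$ onto the eigenvalues $e(x)$, $x\in\Omega$. It
is the quantum counterpart of the region $\{x\in\TT: k\cdot x\in\Omega\}$. When
$\Omega$ is an interval we call this region a \emph{slab}. For example, if $k$
is the $(g+1)$-st coordinate vector, then $\Pi_N(k,\Omega)$ restricts a wave
function to those $Q$ with $Q_1/N\in\Omega$. The other coordinates are left
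free, so lying in a thin slab is a much weaker condition than lying in a small
ball.

\subsection{Results}
Our first theorem concerns eigenfunctions, and more generally states whose
spectrum lies in a short window.

\begin{thm}\label{thm:scars}
Let $0\neq k\in\Z^{2g}$ and $0<\delta,\epsilon<1$. There are $\kappa,K,N_0>0$
such that the following holds for every integer $N\ge N_0$. Let $\Omega$ be a
union of at most $N^\kappa$ disjoint intervals of length at most $N^{-\delta}$.
Let $\psi$ be a unit vector which is a combination of eigenfunctions of $U_N(A)$
whose eigenphases lie in a window of length $1/(K\log N)$. Then
$$\|\Pi_N(k,\Omega)\psi\|^2\le\epsilon .$$
\end{thm}

In particular, for any sequence of normalized eigenfunctions, the mass in
$N^{o(1)}$ slabs of width $N^{-\delta}$ tends to zero. So many slabs suffice to
cover the $N^{-\delta}$-neighbourhood of a periodic orbit, or of any set of box
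dimension zero.

The second theorem concerns the time evolution.

\begin{thm}\label{thm:time}
Let $0\ne k\in\Z^{2g}$, $f\in C^\infty(\TT)$ and $0<\delta,\epsilon<1$. There
are $K,N_0$ such that the following holds for every $N\ge N_0$ and every
interval $\mathcal I$ of at least $K\log N$ integers. For all
$t\in\mathcal I$ with at most $\epsilon|\mathcal I|$ exceptions,
$$\Big|\langle\OPN(f)U^t\phi,U^t\phi\rangle-\int_\TT f\Big|\le\epsilon$$
simultaneously for all intervals $\Omega$ of length $N^{-\delta}$ and all unit
vectors $\phi$ in the range of $\Pi_N(k,\Omega)$.
\end{thm}

There is no upper bound on the length or the position of $\mathcal I$. For all
$N$, equidistribution of localized states was known in a range of times of
order $\log N$, by work of Bonechi and De Bi\`evre \cite{BDB1,BDB2}.
Exceptional times cannot be avoided, since the evolution is periodic. The
length $\log N$ cannot be lowered, since a coherent state stays localized for
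that long.

The scarred eigenfunctions of \cite{FNB} are the spectral components of a
coherent state. In higher dimension this construction gives equidistributed
eigenfunctions, apart from components of negligible total weight.

\begin{thm}\label{thm:components}
Fix $k$, $f$ and $\delta$ as above. Let $\phi$ be a unit vector in the range of
$\Pi_N(k,\Omega)$, where $\Omega$ is an interval of length $N^{-\delta}$. Write
$\phi=\sum c_j\psi_j$, where the $\psi_j$ are normalized eigenfunctions with
distinct eigenvalues. Then, uniformly in $\Omega$ and $\phi$,
$$\sum_j|c_j|^2\Big|\langle\OPN(f)\psi_j,\psi_j\rangle-\int_\TT f\Big|^2\to0
\qquad\text{as }N\to\infty .$$
\end{thm}

All three theorems fail for $g=1$ along the sequence used in \cite{FNB}, where a
coherent state spends a fixed proportion of its time within $N^{-1/4}$ of the
origin. They rest on the following arithmetic statement, in which $\dZ{x}$ is
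the distance from $x$ to the nearest integer.

\begin{thm}\label{thm:residues}
Let $k,n\in\Z^{2g}$ be nonzero, and put $u_t=\omega(k,nA^t)$. Given
$0<\delta,\eta<1$, there are $\kappa,K,N_0>0$ such that for every $N\ge N_0$ and
every interval $\mathcal I$ of at least $K\log N$ integers,
$$\#\Big\{t\in\mathcal I:\ \dZ{\frac{qu_t}N}\le N^{-\delta}
\text{ for some integer }1\le q\le N^\kappa\Big\}\le\eta|\mathcal I| .$$
\end{thm}

The closest earlier result is due to Corvaja, Rudnick and Zannier \cite{CRZ}.
Building on \cite{BCZ}, they proved that $\ord(A,N)/\log N\to\infty$ for all
integer matrices outside an explicit exceptional class. For our matrices this is
contained in Theorem~\ref{thm:residues}, because $\dZ{u_t/N}\le N^{-1/2}$
whenever $t$ is within $c\log N$ of a multiple of the period. Their theorem
controls exact revivals, whereas we must control all partial ones. The method of
\cite{BCZ} and its extensions \cite{Levin,Varju} tolerate residues of size
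$N^\epsilon$ at times up to $K\log N$, where $\epsilon$ shrinks as $K$ grows.
In Theorem~\ref{thm:residues} the residues may be as large as $N^{1-\delta}$.

We do not prove QUE for all $N$. Our theorems do not exclude concentration at
scales $N^{-o(1)}$, and hence do not exclude atoms in a limit measure. The
constant $N_0$ is ineffective.

\subsection{About the proof}
The operator $T_N(nA^t)$ shifts the spectrum of $T_N(k)$ by $u_t/N$. This
reduces the first three theorems to Theorem~\ref{thm:residues}. That theorem in
turn reduces to showing that the points $y\lambda^t$ are rarely within
$N^{-\delta}$ of an algebraic integer, where $\lambda$ is an eigenvalue of $A$
and $y$ has denominator $N$.

We sample time in steps of $m\approx\log N$, and suppose that a positive
proportion of $K$ consecutive samples are small. By \eqref{hyp}, $\lambda$ has a
conjugate $\mu$ which is multiplicatively independent of it. This is what fails
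for $g=1$. We compare two estimates for the number of small points in a family
$y'\lambda^{mi}\mu^{mj}$ with $i,j=O(K)$.

The first is an upper bound $O(K)$, valid for every nonzero $y'$. We prove it in
the appendix from Schmidt's Strong Subspace Theorem. The observation made there,
that a certain exceptional subspace is an algebra, is taken from Evertse and
Ferretti \cite{EF}.

The second estimate is the main new step: for a suitable $y'$ the number is
$\gg K^2$. Since $N$ is rational, a Galois automorphism carries small residues
of $\lambda^{mi}$ to small residues of $\mu^{mi}$. We cannot simply multiply
them, as a product of two residues of size $N^{1-\delta}$ need not be small.
Instead we show that multiplication by $\lambda^{mh}$ modulo $N$ lifts, for many
$h$, to a rational matrix of bounded dimension and small height. The lifts are
found by repeatedly replacing a set $S$ of times by $S\cap(S-h)$, a device
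familiar in additive combinatorics (compare \cite{Sanders}). They are
multiplicative in characteristic zero. Their eigenvalues therefore have very
small height on a smaller set of $h$, still of positive density, and these
eigenvalues can be multiplied.

\section{Prerequisites}

\subsection{Slabs}
The translation operators satisfy
$$T_N(k)T_N(n)=e\big(\omega(k,n)/2N\big)\,T_N(k+n).$$
Hence $T_N(n)^j=T_N(jn)$, and $T_N(n)$ maps the $e(x)$-eigenspace of $T_N(k)$ to
the $e(x+\omega(k,n)/N)$-eigenspace. So if $\Omega$ is an interval of length at
most $r$, then
\begin{equation}\label{vanish}
\Pi_N(k,\Omega)\,T_N(n)\,\Pi_N(k,\Omega)=0\qquad\text{unless }
\dZ{\omega(k,n)/N}\le r .
\end{equation}

\begin{lem}\label{lem:overlap}
Let $\Omega,\Omega'$ be intervals of length at most $r$, and let $R\ge1$ be an
integer with $Rr\le\frac12$. If $\dZ{q\,\omega(k,n)/N}>r$ for $1\le q\le R$, then
$$\|\Pi_N(k,\Omega)\,\Pi_N(n,\Omega')\|^2\le 2/R .$$
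\end{lem}

\begin{proof}
Call the two projections $\Pi$ and $\Pi'$. Let $x$ be the midpoint of $\Omega'$,
and put
$$\Phi=\frac1R\sum_{0\le j<R}e(-jx)\,T_N(jn).$$
For $|s|\le 1/(4R)$ we have $|R^{-1}\sum_{0\le j<R}e(js)|^2\ge\frac12$, so that
$\Pi'\le2\Phi^*\Phi$. By \eqref{vanish}, $\Pi\Phi^*\Phi\Pi=R^{-1}\Pi$. Thus
$\|\Pi\Pi'\Pi\|\le2/R$.
\end{proof}

\subsection{The eigenvalues of $A$}
Let $F$ be the splitting field of the characteristic polynomial of $A$, let
$d=[F:\Q]$, and let $\OO$ be its ring of integers. Fix an eigenvalue $\lambda$
of $A$. It is a unit of $\OO$.

For an algebraic number $x$, we write $|x|$ for the largest absolute value of a
conjugate of $x$; for an embedding $\iota$ into $\C$, $|\iota x|$ is the usual
absolute value. A nonzero algebraic integer has $|x|\ge1$. For $x$ in $F$ or in
$F/\OO$, put $\dO{x}=\min_{z\in\OO}|x-z|$. Let
$$G_N=N^{-1}\OO/\OO ,$$
a group of order $N^d$. By a \emph{generator} of $G_N$ we mean a generator as
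an $\OO$-module.

\begin{lem}\label{lem:independent}
There is an automorphism $\sigma$ of $F$ such that $\lambda$ and
$\mu=\sigma(\lambda)$ are multiplicatively independent.
\end{lem}

\begin{proof}
By \eqref{hyp}, $\lambda$ is not a root of unity, so it has positive Weil
height. Its conjugates have the same height. A conjugate $\mu$ which is
multiplicatively dependent on $\lambda$ therefore satisfies
$\mu^b=\lambda^{\pm b}$ for some $b\ge1$. If this held for all conjugates, a
power of $\lambda$ would have degree at most two, contrary to \eqref{hyp}.
\end{proof}

We fix such $\sigma$ and $\mu$ from now on.

\begin{lem}\label{lem:basis}
Let $u_t=\omega(k,nA^t)$ with $k,n\neq0$, and let $b\ge1$. There are an integer
$a\ge1$ and $\beta_0,\dots,\beta_{2g-1}\in\OO$ such that
$$a\lambda^t=\sum_{0\le i<2g}\beta_i\,u_{t+bi}\qquad\text{for all }t\in\Z .$$
\end{lem}

\begin{proof}
The $2g$ sequences $t\mapsto u_{t+bi}$ and the sequence $\lambda^t$ satisfy the
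recurrence given by the characteristic polynomial of $A$, which has order $2g$.
It suffices to show that the former are independent over $\Q$, and hence over
$F$. A nontrivial rational combination of them equals $\omega(k,n'A^t)$, where
$n'=nP(A^b)$ and $P\ne0$ has degree less than $2g$. By \eqref{hyp}, $n'\ne0$ and
the vectors $n'A^t$ span $\Q^{2g}$. So the combination is not zero.
\end{proof}

\subsection{Lattices}\label{sec:lattices}
We use some standard facts from the geometry of numbers, see \cite{Cassels} and
\cite[Chapter 3]{TV}. In a normed space of dimension $n$, normalize volume so
that the unit ball has volume one. Let $\Lambda$ be a lattice with successive
minima $s_1\le\dots\le s_n$. Then, with constants depending only on $n$,
\begin{equation}\label{minkowski}
\covol\Lambda\asymp s_1\cdots s_n,\qquad
\#\{x\in\Lambda:|x|\le X\}\asymp\prod_i\max(1,X/s_i),
\end{equation}
and $\Lambda$ has a basis of vectors of norm $\ll s_n$. If a linear map between
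two such spaces has norm at most one and multiplies volumes by $\Delta>0$, then
its inverse has norm $\ll1/\Delta$. This follows on comparing both norms with
Euclidean ones.

\subsection{Progressions}\label{sec:progressions}
We need two results from additive combinatorics.

\emph{Szemer\'edi's theorem} \cite{Sz}. Given $\eta>0$ and $\ell$, there is $w$
such that any $\eta w$ or more out of $w$ consecutive integers include an
arithmetic progression of length $\ell$.

\emph{The Bogolyubov--Ruzsa lemma} \cite{Ruzsa}, \cite[Chapter 4]{TV}. Given
$\eta>0$, there are $r_0\ge1$ and $\eta^*>0$ with the following property. If
$\mathcal D\subset[-K,K]$ is a set of at least $\eta K$ integers, then
$\mathcal D+\mathcal D-\mathcal D-\mathcal D$ contains a set
\begin{equation}\label{gap}
\{n_1h_1+\dots+n_rh_r:\ n_i\in\Z,\ |n_i|\le L_i\}
\end{equation}
with at least $\eta^*K$ elements. Here $1\le r\le r_0$, and the $h_i$ and
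$L_i\ge1$ are integers.

\section{Proofs of the theorems}

We first deduce the quantum statements from Theorem~\ref{thm:residues}.

\subsection{Proof of Theorem~\ref{thm:scars}}
Apply Theorem~\ref{thm:residues} with $n=k$ and $\eta=\epsilon/3$, and call the
resulting constants $\kappa_0$ and $K_0$. We may assume $\kappa_0\le\delta/2$.
Put $\kappa=\kappa_0/5$ and $L=\lceil K_0\log N\rceil$. By \eqref{egorov},
$$\Pi_t:=U^{-t}\,\Pi_N(k,\Omega)\,U^t=\Pi_N(kA^t,\Omega).$$
Suppose that $t$ is not one of the times counted in Theorem~\ref{thm:residues}.
Applying Lemma~\ref{lem:overlap} with $R=\lfloor N^{\kappa_0}\rfloor$ to each
pair of intervals of $\Omega$, we get
$$\|\Pi_0\Pi_t\|\ll N^{2\kappa-\kappa_0/2}=N^{-\kappa_0/10}.$$
The operator $\sum_{0\le t<L}\Pi_t$ has the same norm as the block matrix
$(\Pi_s\Pi_t)_{0\le s,t<L}$, and $\|\Pi_s\Pi_t\|=\|\Pi_0\Pi_{t-s}\|$. By Schur's
test,
$$\Big\|\frac1L\sum_{0\le t<L}\Pi_t\Big\|
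\le\max_s\frac1L\sum_{0\le t<L}\|\Pi_0\Pi_{t-s}\|
\le\frac\epsilon3+O(N^{-\kappa_0/10}).$$

Now let $\theta$ be the centre of the window. For $0\le t<L$ we have
$\|U^t\psi-e(t\theta)\psi\|\le\pi L/(K\log N)$, and hence
$$\|\Pi_0\psi\|^2\le\langle\Pi_t\psi,\psi\rangle+\frac{2\pi L}{K\log N}.$$
Average over $t$, and choose $K$ so large that the last term is at most
$\epsilon/3$. \qed

\subsection{Proof of Theorem~\ref{thm:time}}
Choose a finite nonempty set $\mathcal N$ of nonzero frequencies such that the
sum of $|\widehat f(n)|$ over the remaining nonzero $n$ is at most $\epsilon$.
Apply Theorem~\ref{thm:residues} to each $n\in\mathcal N$, with
$\eta=\epsilon/|\mathcal N|$. For all but $\epsilon|\mathcal I|$ times
$t\in\mathcal I$ we get $\dZ{\omega(k,nA^t)/N}>N^{-\delta}$ for all
$n\in\mathcal N$. For such $t$, \eqref{egorov} and \eqref{vanish} give
$$\langle T_N(n)U^t\phi,U^t\phi\rangle=\langle T_N(nA^t)\phi,\phi\rangle=0,
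\qquad n\in\mathcal N,$$
and the theorem follows. \qed

\subsection{Proof of Theorem~\ref{thm:components}}
Since the Fourier series of $f$ converges absolutely, we may take
$\OPN(f)=T_N(n)$ with $n\ne0$. As $L\to\infty$, the operators
$X_L=L^{-1}\sum_{0\le t<L}T_N(nA^t)$ converge to $\sum_jP_jT_N(n)P_j$, where the
$P_j$ are the projections onto the eigenspaces of $U$. So the sum in the theorem
is at most $\lim_L\|X_L\phi\|^2$. By \eqref{vanish},
$$\|X_L\phi\|^2\le\frac1L\max_s|\mathcal T_s|,\qquad
\mathcal T_s=\{0\le t<L:\ \dZ{(u_t-u_s)/N}\le N^{-\delta}\}.$$

Fix $w\ge2$. At most $L/w+1$ elements of $\mathcal T_s$ have no successor in
$\mathcal T_s$ within distance $w$. Every other element satisfies
$\dZ{(u_{t+b}-u_t)/N}\le2N^{-\delta}$ for some $1\le b\le w$. Apply
Theorem~\ref{thm:residues} to the nonzero vectors $n(A^b-I)$, with $\delta/2$ in
place of $\delta$ and $\eta=w^{-2}$. This gives $|\mathcal T_s|\le2L/w+1$ for
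$N\ge N_0(w)$ and large $L$. Hence the sum is at most $2/w$. \qed

\subsection{Proof of Theorem~\ref{thm:residues}}
The two estimates described in the introduction are as follows. In both, the
constants are independent of the integer $K$, while the threshold for $N$ may
depend on it.

\begin{prop}\label{prop:upper}
For $0<\delta<1$ there is $C=C(\delta)$ with the following property. Given
$K\ge1$, for all sufficiently large $N$, all integers $m$ with
$\log N\le m\le3\log N$, and all nonzero $y\in G_N$,
$$\#\{(i,j)\in\Z^2:\ |i|,|j|\le K,\ \dO{y\lambda^{mi}\mu^{mj}}\le N^{-\delta}\}
\le CK .$$
\end{prop}

\begin{prop}\label{prop:lower}
For $0<\delta,\eta<1$ there are $0<\delta',\eta'<1$ such that, given $K\ge1$, the
following holds for all sufficiently large $N$. Let $v\in\OO^\times$, let $y$ be
a generator of $G_N$, and suppose that
\begin{equation}\label{dense}
\#\{0\le j<K:\ \dO{yv^j}\le N^{-\delta}\}\ge\eta K .
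\end{equation}
Then there are a nonzero $y'\in G_N$ and a set $\mathcal P\subset[-4K,4K]$ of at
least $\eta'K$ integers such that
$$\dO{y'v^i\sigma(v)^j}\le N^{-\delta'}\qquad\text{for all }i,j\in\mathcal P .$$
\end{prop}

Proposition~\ref{prop:upper} is proved in Appendix~\ref{sec:appendix}, and
Proposition~\ref{prop:lower} in Section~\ref{sec:lower}. Take $v=\lambda^m$, so
that $\sigma(v)=\mu^m$. If \eqref{dense} holds for a large $N$, the two
propositions give $(\eta'K)^2\le4C(\delta')K$. Choosing $K$ to violate this, we
obtain:

\begin{cor}\label{cor:vector}
For $0<\delta,\eta<1$ there is $K$ such that for all sufficiently large $N$, all
integers $m$ with $\log N\le m\le3\log N$, and all generators $y$ of $G_N$,
$$\#\{0\le j<K:\ \dO{y\lambda^{mj}}\le N^{-\delta}\}<\eta K .$$
\end{cor}

We now prove Theorem~\ref{thm:residues}. Let $w$ be given by Szemer\'edi's
theorem for density $\eta/2$ and length $2g$, and put $\eta_0=\eta/(6w^2)$. Let
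$K_0$ be given by Corollary~\ref{cor:vector} for $\delta/2$ and $\eta_0$. Put
$$K=2K_0,\qquad\kappa=\frac{\delta}{8gK_0},\qquad m=\lceil\log N\rceil .$$
Let $\mathcal B\subset\mathcal I$ be the set counted in the theorem. Suppose that
$|\mathcal B|>\eta|\mathcal I|$ and that $N$ is large.

Cut $\mathcal I$ into blocks of length $w$ and a shorter remainder. At least
$\eta|\mathcal I|/(3w)$ blocks contain $\eta w/2$ or more elements of
$\mathcal B$, and each of them contains a progression of length $2g$ in
$\mathcal B$. Hence for some $1\le b\le w$, the set
$$\mathcal B'=\{t:\ t+bi\in\mathcal B\text{ for }0\le i<2g\}$$
has at least $2\eta_0|\mathcal I|$ elements. Since $|\mathcal I|\ge K_0m$, we can
cover $\mathcal I$ by at most $2|\mathcal I|/K_0$ progressions
$\{t_0+mj:0\le j<K_0\}$. One of them meets $\mathcal B'$ in a set $\mathcal B''$
with at least $\eta_0K_0$ elements.

Each of the times $t+bi$, with $t\in\mathcal B''$ and $0\le i<2g$, comes with a
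multiplier of size at most $N^\kappa$. The product $q$ of these multipliers is at
most $N^{\delta/4}$, and $\dZ{qu_{t+bi}/N}\le N^{-3\delta/4}$ for all these
times. By Lemma~\ref{lem:basis},
$$\dO{aq\lambda^t/N}\ll N^{-3\delta/4}\qquad(t\in\mathcal B''),$$
where $a$ and the implied constant are bounded independently of $N$.

Let $N'$ be the denominator of $aq/N$ in lowest terms. Then
$N^{1/2}\le N'\le N$, so $\log N'\le m\le3\log N'$. The element
$y=aq\lambda^{t_0}/N$ generates $G_{N'}$, and
$\dO{y\lambda^{mj}}\le(N')^{-\delta/2}$ for at least $\eta_0K_0$ values of
$0\le j<K_0$. This contradicts Corollary~\ref{cor:vector}. \qed

\section{Proof of Proposition~\ref{prop:lower}}\label{sec:lower}

We fix the parameters
\begin{equation}\label{parameters}
\rho_0=\lceil2d/\delta\rceil,\qquad c=\frac{\delta^2}{24d},\qquad
\epsilon=\frac{c}{200\rho_0^4}.
\end{equation}
The constants $\eta_1,\eta_2,r_0,\delta',\eta'$ below depend only on $F$,
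$\delta$ and $\eta$. Fix $K$, and consider any sequence $N\to\infty$ with data
$v,y$ satisfying \eqref{dense}. It suffices to prove the conclusion for all large
$N$ in a subsequence. Implied constants and $o(1)$ terms may depend on $K$.
Passing to a subsequence, we assume that the set $\mathcal T$ counted in
\eqref{dense} is independent of $N$.

\subsection{A stable set of times}
For a nonempty set $S$ of integers in $[0,K)$, let
$$\Lambda(S)=\{x\in F^S:\ \text{there is $\xi\in G_N$ with }
x_j\equiv\xi v^j\bmod\OO\text{ for all }j\in S\}.$$
The element $\xi$ is determined by $x$, and we call it $\pi(x)$. The map
$\pi:\Lambda(S)\to G_N$ is onto, with kernel $\OO^S$. We view $\Lambda(S)$ as a
lattice in $(F\otimes\R)^S$ with the norm $|x|=\max_j|x_j|$. Note that
\begin{equation}\label{injective}
\pi(x)=0\text{ and }|x|<1\quad\Longrightarrow\quad x=0 .
\end{equation}

The successive minima of $\Lambda(S)$ lie between $1/N$ and $O(1)$, and their
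product is $\asymp N^{-d}$. After passing to a subsequence we may write them, for
all $S$ at once, as $N^{-\tau_i(S)+o(1)}$, where
$$1\ge\tau_1(S)\ge\tau_2(S)\ge\dots\ge0,\qquad\sum_i\tau_i(S)=d .$$
We put $\tau_i(S)=0$ when $i$ exceeds the rank. For $\theta>0$ let
$B(S,\theta)=\{x\in\Lambda(S):|x|\le N^{-\theta}\}$. By \eqref{minkowski},
\begin{equation}\label{count}
\#B(S,\theta)=N^{\varphi_S(\theta)+o(1)},\qquad
\varphi_S(\theta)=\sum_i\max(\tau_i(S)-\theta,0).
\end{equation}
Define the energy of $S$ by $\mathcal E(S)=\sum_i\tau_i(S)^2$. It lies in
$[0,d]$.

\begin{lem}\label{lem:energy}
If $\emptyset\ne S'\subset S$, then
$\sum_i(\tau_i(S')-\tau_i(S))^2\le\mathcal E(S')-\mathcal E(S)$.
\end{lem}

\begin{proof}
Write $\tau_i=\tau_i(S)$ and $\tau_i'=\tau_i(S')$. By \eqref{injective},
restriction of coordinates maps $B(S,\theta)$ injectively into $B(S',\theta)$ for
large $N$. So $\varphi_{S'}\ge\varphi_S$. Since
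$\sum_{i\le l}\tau_i=\inf_{\theta>0}(\varphi_S(\theta)+l\theta)$, all partial
sums of $\tau_i'-\tau_i$ are nonnegative. Summation by parts gives
$\sum_i\tau_i(\tau_i'-\tau_i)\ge0$, which is equivalent to the claim.
\end{proof}

Put $S_h=S\cap(S-h)$, and call $h$ \emph{popular} for $S$ if
$|S_h|\ge|S|^2/(4K)$. As $\sum_{|h|<K}|S_h|=|S|^2$, there are at least $|S|/2$
popular $h$.

Start with $S=\mathcal T$. As long as some popular $h$ has
$\mathcal E(S_h)>\mathcal E(S)+\epsilon^2$, replace $S$ by $S_h$. This can happen
at most $d/\epsilon^2$ times, and each step replaces the density $\alpha=|S|/K$
by at least $\alpha^2/4$. We end with a set $S\subset\mathcal T$ whose set
$\mathcal D$ of popular differences satisfies $|\mathcal D|\ge\eta_1K$. By
Lemma~\ref{lem:energy},
\begin{equation}\label{stable}
|\tau_i(S_h)-\tau_i(S)|\le\epsilon\qquad\text{for all $i$ and all }
h\in\mathcal D .
\end{equation}

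Since $S\subset\mathcal T$, there is $x^0\in B(S,\delta)$ with $\pi(x^0)=y$. In
particular $\tau_1(S)\ge\delta$. At most $2d/\delta$ of the $\tau_i(S)$ are
$\ge\delta/2$. So there is an interval
$(\theta-2c,\theta+2c)\subset[\delta/2,\delta]$ containing none of them. Fix this
$\theta$, and let $\rho$ be the number of $i$ with $\tau_i(S)>\theta$. Then
$1\le\rho\le\rho_0$.

Let $M$ be the intersection of $\Lambda(S)$ with the span of vectors attaining
the first $\rho$ minima. For $h\in\mathcal D$ define $M_h\subset\Lambda(S_h)$ in
the same way. By \eqref{stable} and the choice of $\theta$, for large $N$ we have
$$B(S,\theta)\subset M,\qquad B(S_h,\theta)\subset M_h,$$
and $M$ and $M_h$ have bases of vectors of norm at most $N^{-\theta-c+o(1)}$. In
particular $x^0\in M$. Put $V=M\otimes\Q$, with the induced norm.

\subsection{Lifting multiplication by $v^h$}
For $h\in\Z$ and $Y\in GL(V)$, consider the integers $q$ such that, for both
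signs,
\begin{equation}\label{denominator}
qY^{\pm1}M\subset M,\qquad
\pi(qY^{\pm1}x)=qv^{\pm h}\pi(x)\quad\text{for all }x\in M .
\end{equation}
They form a nonzero ideal of $\Z$. Let $q(h,Y)$ be its positive generator, and
put
$$H(h,Y)=q(h,Y)\cdot\max(\|Y\|,\|Y^{-1}\|).$$
Both factors are at least one, and are unchanged when $(h,Y)$ is replaced by
$(-h,Y^{-1})$. Directly from the definition,
\begin{equation}\label{submult}
\begin{gathered}
q(h+h',YY')\ \text{ divides }\ q(h,Y)\,q(h',Y'),\\
H(h+h',YY')\le H(h,Y)\,H(h',Y').
\end{gathered}
\end{equation}

\begin{lem}\label{lem:lift}
Let $N$ be large.

\noindent{\rm(i)} For each $h\in\mathcal D$ there is $Y$ with
$H(h,Y)\le N^{4\rho\epsilon}$.

\noindent{\rm(ii)} If $H(0,Y)\le N^{\delta/2}$, then $Y$ is the identity.
\end{lem}

\begin{proof}
(i) Define $R,R':\Lambda(S)\to\Lambda(S_h)$ by $(Rx)_j=x_j$ and
$(R'x)_j=x_{j+h}$. Then
\begin{equation}\label{RR}
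\pi(Rx)=\pi(x),\qquad\pi(R'x)=v^h\pi(x).
\end{equation}
Neither map increases norms. So both send a short basis of $M$ into
$B(S_h,\theta)$, and hence $M$ into $M_h$. By \eqref{injective} both are
injective on $B(S,\theta)$.

Let $\nu\le\infty$ be the index of $RM$ in $M_h$, and put
$X=\lfloor N^{c/2}\rfloor$. Consider the sums of at most $X$ terms, each of which
is plus or minus a vector from the short basis of $M_h$. These sums have norm at
most $N^{-\theta}$, and they represent at least $\min(\nu,X)$ cosets of $RM$.
Adding the elements of $R\,B(S,\theta)$ to representatives of these cosets, we
find $\min(\nu,X)\cdot\#B(S,\theta)$ distinct vectors of $\Lambda(S_h)$ of norm
at most $2N^{-\theta}$. By \eqref{minkowski}, \eqref{count} and \eqref{stable},
$$\min(\nu,X)\le N^{\varphi_{S_h}(\theta)-\varphi_S(\theta)+o(1)}
\le N^{\rho\epsilon+o(1)}.$$
Since $\rho\epsilon<c/2$, this gives $\nu\le N^{\rho\epsilon+o(1)}$.

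Thus $R$ is an isomorphism from $V$ to $M_h\otimes\Q$. By \eqref{minkowski} and
\eqref{stable} it multiplies volumes by
$$\nu\,\covol(M_h)/\covol(M)\ge N^{-\rho\epsilon+o(1)} .$$
By \S\ref{sec:lattices}, $\|R^{-1}\|\le N^{\rho\epsilon+o(1)}$. The same bounds
hold for $R'$ and its index $\nu'$.

Put $Y=R^{-1}R'$. By \eqref{RR}, the integer $q=\nu\nu'$ satisfies
\eqref{denominator}. Hence $H(h,Y)\le N^{3\rho\epsilon+o(1)}$.

(ii) Let $x$ be a vector from the short basis of $M$, and let $q=q(0,Y)$. The
vector $qYx-qx$ lies in $M$ and is killed by $\pi$. Its norm is at most
$2N^{\delta/2-\theta-c+o(1)}<1$. So it vanishes by \eqref{injective}.
\end{proof}

Put $\beta=16\rho\epsilon$. By \eqref{parameters},
\begin{equation}\label{beta}
4\beta\le\delta/2,\qquad2\beta\le1/(2\rho^3).
\end{equation}
Call $Y$ a \emph{lift} of $h$ if $H(h,Y)\le N^\beta$. By
Lemma~\ref{lem:lift}(i) and \eqref{submult}, every element of
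$\mathcal D+\mathcal D-\mathcal D-\mathcal D$ has a lift. Apply
Lemma~\ref{lem:lift}(ii) to products of at most four lifts and their inverses. It
shows that an integer $h$ has at most one lift $Y_h$, that any two lifts commute,
and that $Y_{h+h'}=Y_hY_{h'}$ whenever all three exist.

By \S\ref{sec:progressions}, $\mathcal D+\mathcal D-\mathcal D-\mathcal D$
contains a progression \eqref{gap} with $r\le r_0$ and at least $\eta_2K$
elements. Put $Z_i=Y_{h_i}$. These maps commute, and
\begin{equation}\label{box}
H\Big(\sum_in_ih_i,\ \prod_iZ_i^{n_i}\Big)\le N^\beta
\qquad\text{whenever }|n_i|\le L_i\text{ for all }i .
\end{equation}

The rank $r$ may be much larger than $1/\beta$, so the product of the
denominators of the $Z_i$ may be too large for us. Their least common multiple is
not.

\begin{lem}\label{lem:lcm}
The least common multiple $q$ of the numbers $q(h_i,Z_i)$ is at most
$N^{2\beta}$.
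\end{lem}

\begin{proof}
For $\mathbf n\in\{0,1\}^r$ put $q_{\mathbf n}=q(\sum n_ih_i,\prod Z_i^{n_i})$,
which is at most $N^\beta$. If $\mathbf n$ and $\mathbf n'$ differ exactly in the
$i$-th place, then $q(h_i,Z_i)$ divides $q_{\mathbf n}q_{\mathbf n'}$, by
\eqref{submult}. So the $2^{r-1}$-th power of each $q(h_i,Z_i)$ divides
$\prod_{\mathbf n}q_{\mathbf n}$. The same is then true of $q$, and the lemma
follows.
\end{proof}

\subsection{Passing to eigenvalues}
The $Z_i$ have at most $\rho$ systems of joint eigenvalues, and these are
permuted by the Galois group of $\overline\Q/\Q$. So the $Z_i$ can be put
simultaneously in triangular form over a field $E\supset F$ of degree
$$D=[E:\Q]\le D_0:=d\,\rho_0! .$$
Let $\zeta_{i1},\dots,\zeta_{i\rho}$ be the diagonal entries of $Z_i$. The
numbers $q\zeta_{il}$ are algebraic integers.

\begin{lem}\label{lem:ideal}
There are an ideal $\mathfrak b$ of $\OO_E$, with $N\in\mathfrak b$ and
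$\Nm\mathfrak b\ge N^{D/(2\rho^3)}$, and eigenvalues $\zeta_i,\zeta_i'$ of $Z_i$
which are units at the primes dividing $\mathfrak b$, such that
$$v^{h_i}\equiv\zeta_i,\qquad\sigma(v)^{h_i}\equiv\zeta_i'\pmod{\mathfrak b},
\qquad1\le i\le r .$$
\end{lem}

\begin{proof}
For any indices $i_1,\dots,i_\rho$ we have
$$\prod_{l=1}^\rho(qZ_{i_l}-q\zeta_{i_ll})=0,$$
because the $l$-th factor is triangular with $l$-th diagonal entry zero. Extend
$\pi$ to an $\OO_E$-linear map $M\otimes_\Z\OO_E\to E/\OO_E$. Apply the identity
to $x^0$, and then apply $\pi$. By \eqref{denominator} we find that
$\prod_lq(v^{h_{i_l}}-\zeta_{i_ll})$ annihilates $y$ in $E/\OO_E$. As $y$
generates $G_N$, this product is divisible by $N$. Hence the ideals
$$\mathfrak a_l=\big(N,\ q(v^{h_1}-\zeta_{1l}),\ \dots,\ q(v^{h_r}-\zeta_{rl})\big)$$
satisfy $\mathfrak a_1\cdots\mathfrak a_\rho\subset N\OO_E$.

Since $\sigma(y)$ also generates $G_N$, the same argument applies to the additive
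map $\sigma\circ\pi$. It gives
$\mathfrak a_1'\cdots\mathfrak a_\rho'\subset N\OO_E$, where $\mathfrak a_l'$ is
defined with $\sigma(v)$ in place of $v$.

For each prime $\mathfrak p$ of $E$ there are therefore $l,l'$ such that
$\ord_{\mathfrak p}(\mathfrak a_l+\mathfrak a_{l'}')\ge\ord_{\mathfrak p}(N)/\rho$.
So the product of the norms of the $\rho^2$ ideals
$\mathfrak a_l+\mathfrak a_{l'}'$ is at least $N^{D/\rho}$. Choose one of them,
$\mathfrak a$, with norm at least $N^{D/\rho^3}$, and put $\zeta_i=\zeta_{il}$
and $\zeta_i'=\zeta_{il'}$. Let
$\mathfrak b=\mathfrak a(\mathfrak a+q\OO_E)^{-1}$. Its norm is at least
$q^{-D}\Nm\mathfrak a$, which suffices by Lemma~\ref{lem:lcm} and \eqref{beta}.
If $\mathfrak p$ divides $\mathfrak b$, then
$$\ord_{\mathfrak p}(v^{h_i}-\zeta_i)\ge
\ord_{\mathfrak p}\mathfrak a-\ord_{\mathfrak p}q
=\ord_{\mathfrak p}\mathfrak b>0,$$
and likewise for $\sigma(v)^{h_i}-\zeta_i'$. Since $v$ is a unit, the lemma
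follows.
\end{proof}

\subsection{Constructing $y'$}
Put $J=16r_0\rho_0^3D_0^3$ and $\ell_i=\lfloor L_i/J\rfloor$, and let
$$\mathcal P=\Big\{\sum_in_ih_i:\ |n_i|\le\ell_i\Big\}\subset[-4K,4K].$$
The progression \eqref{gap} is covered by $(2J)^r$ translates of $\mathcal P$. So
$|\mathcal P|\ge\eta'K$, with $\eta'=(2J)^{-r_0}\eta_2$.

For integer vectors $\mathbf n=(n_1,\dots,n_r,n_1',\dots,n_r')$ with
$|n_i|,|n_i'|\le\ell_i$, put
$$w_{\mathbf n}=v^{\sum n_ih_i}\,\sigma(v)^{\sum n_i'h_i},\qquad
\alpha_{\mathbf n}=\prod_i\zeta_i^{n_i}(\zeta_i')^{n_i'} .$$
By Lemma~\ref{lem:ideal},
$w_{\mathbf n}\equiv\alpha_{\mathbf n}\bmod\mathfrak b$. We must find $y'$ for
which all the $\dO{y'w_{\mathbf n}}$ are small.

We first bound the heights of the $\alpha_{\mathbf n}$. Let $\zeta$ be $\zeta_i$
or $\zeta_i'$. The numbers $\zeta^{\pm J\ell_i}$ and their conjugates are
eigenvalues of $Z_i^{\pm J\ell_i}$. By \eqref{box} we get
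$|\zeta^{\pm J\ell_i}|\le N$, so that $|\zeta^n|\le N^{1/J}$ for $|n|\le\ell_i$.
We also get a positive integer $q'\le N$ such that both $q'\zeta^{\pm J\ell_i}$
are integral. Thus the $J$-th power of the ideal
$\prod_{\mathfrak p}\mathfrak p^{\ell_i|\ord_{\mathfrak p}\zeta|}$ divides $q'$.
The norm of this ideal is at most $N^{D/J}$, and it is a common denominator for
the $\zeta^n$ with $|n|\le\ell_i$. Taking the product over the $2r$ choices of
$\zeta$, we obtain an integer $Q\ge1$ such that for all $\mathbf n$,
$$Q\alpha_{\mathbf n}\in\OO_E,\qquad|Q\alpha_{\mathbf n}|\le X:=N^{4rD/J}.$$
By the choice of $J$, we have $X^D\le N^{1/(4\rho^3D)}$.

The numbers $Q\alpha_{\mathbf n}$ generate a lattice of some rank $b\le D$. Its
nonzero vectors have norm at least one, so its covolume is $\gg1$. Any $b$
independent vectors among the $Q\alpha_{\mathbf n}$ therefore generate a
sublattice of index $\ll X^D$. Choose such vectors, with subscripts
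$\mathbf n_1,\dots,\mathbf n_b$, and let $\Delta$ be the index. By Cramer's rule,
for each $\mathbf n$ there are integers $a_j\ll X^D$ with
$\Delta\alpha_{\mathbf n}=\sum_ja_j\alpha_{\mathbf n_j}$. Hence
\begin{equation}\label{relation}
\Delta w_{\mathbf n}\equiv\sum_{j=1}^ba_jw_{\mathbf n_j}\pmod{\mathfrak c},
\qquad\mathfrak c=\mathfrak b\cap\OO .
\end{equation}

As $\mathfrak c\OO_E\subset\mathfrak b$, the subgroup $\mathfrak c^{-1}/\OO$ of
$G_N$ has at least $N^{d/(2\rho^3)}$ elements. Map it to the torus
$((F\otimes\R)/\OO)^b$, of dimension $db$, by
$\xi\mapsto(\xi w_{\mathbf n_j})_j$. The pigeonhole principle gives a nonzero
$\xi\in\mathfrak c^{-1}/\OO$ with
$$\dO{\xi w_{\mathbf n_j}}\ll N^{-1/(2\rho^3D)},\qquad1\le j\le b .$$
Put $y'=\Delta\xi$. By \eqref{relation}, for all $\mathbf n$,
$$\dO{y'w_{\mathbf n}}\ll X^DN^{-1/(2\rho^3D)}\le N^{-1/(4\rho^3D)} .$$
For large $N$ this is at most $N^{-\delta'}$, where $\delta'=1/(5\rho_0^3D_0)$.

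Finally, $y'\ne0$. Indeed, the smallest representative $z$ of
$\xi w_{\mathbf n_1}$ is nonzero and satisfies $|\Delta z|<1$, so
$\Delta z\notin\OO$. This completes the proof. \qed

\appendix
\section{Counting small points with two parameters}\label{sec:appendix}

Here we prove Proposition~\ref{prop:upper}. Returns of a two-parameter family of
powers to the much shorter interval $[-N^\epsilon,N^\epsilon]$ modulo $N$ were
studied by Varj\'u \cite{Varju}, also by means of the Subspace Theorem.

\subsection{The Strong Subspace Theorem}
We use the following result of Schmidt \cite[Chapter VI, Theorem 3A]{Schmidt}.

\begin{thm}\label{thm:schmidt}
Let $\mathcal L_1,\dots,\mathcal L_R$ be linearly independent linear forms in $R$
variables with real algebraic coefficients, and let $c_1,\dots,c_R$ be real
numbers. For $Q>1$, let $s_1(Q)\le\dots\le s_R(Q)$ be the successive minima of
$\Z^R$ for the norm $\max_l|\mathcal L_l(x)|Q^{-c_l}$. Suppose that for some
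$1\le r<R$ and $\epsilon>0$ we have $s_r(Q)<s_{r+1}(Q)Q^{-\epsilon}$ for all $Q$
in an unbounded set. Then there is a fixed rational subspace of dimension $r$
which, for all $Q$ in an unbounded subset, contains vectors attaining the first
$r$ minima.
\end{thm}

Schmidt assumes that $\sum c_l=0$. This is no restriction, since adding a
constant to all the $c_l$ rescales all the minima by the same factor.

\subsection{Proof of Proposition~\ref{prop:upper}}
Fix $K$. There are only finitely many sets of pairs $(i,j)$ with $|i|,|j|\le K$.
So it suffices to bound the size of a set which occurs, for suitable $m$ and $y$,
along an infinite sequence of $N$. Let $\gamma_1,\dots,\gamma_n$ be the
corresponding units $\lambda^i\mu^j$, and assume $n\ge2$. They are distinct by
Lemma~\ref{lem:independent}. For every embedding $\iota:F\to\C$ we have
$\log|\iota\gamma_a|\le c_0K$, where $c_0$ depends only on $\lambda$.

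Choose representatives $y_a\in F$ of $y\gamma_a^m$ with $|y_a|\le N^{-\delta}$,
and put
$$x_a=y_a\gamma_a^{-m},\qquad1\le a\le n .$$
All the $x_a$ are congruent to $y$ modulo $\OO$.

Each value is taken by a bounded number of the $x_a$. Indeed, $Ny_b$ is a nonzero
algebraic integer with $|Ny_b|\le N$, so all its conjugates have absolute value
at least $N^{1-d}$. If $x_a=x_b$, it follows that
$$|\gamma_a/\gamma_b|^m=|y_a/y_b|\le N^d\le e^{dm},$$
and $\OO$ has only finitely many elements $\gamma$ with $|\gamma|\le e^d$. It
therefore suffices to prove the following lemma.

\begin{lem}
For infinitely many $N$ in the sequence, the $x_a$ take at most
$1+4c_0K/\delta$ distinct values.
\end{lem}

\begin{proof}
Consider the lattice
$$\Lambda=\Big\{w\in\OO^n:\ \sum_aw_a=0\Big\},$$
of rank $R=d(n-1)$, with the norm $|w|_m=\max_a|w_a\gamma_a^{-m}|$.

For each embedding $\iota$ choose an index $a(\iota)$ which maximizes
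$|\iota\gamma_a|$, making the same choice for complex conjugate embeddings.
Because $\sum_aw_a=0$, omitting the terms $|\iota(w_a\gamma_a^{-m})|$ with
$a=a(\iota)$ changes the norm by a factor at most $n$. Separate real and
imaginary parts, and fix a $\Z$-basis of $\Lambda$. We see that $|w|_m$ is
comparable, uniformly in $m$, with a norm of the kind in
Theorem~\ref{thm:schmidt}. Here $Q=e^m$, and the $c_l$ are the numbers
$\log|\iota\gamma_a|$ with $a\ne a(\iota)$. As the $\gamma_a$ are units,
$$\sum_lc_l=-\sum_\iota\log|\iota\gamma_{a(\iota)}|\ge-c_0dK .$$
By \eqref{minkowski}, the product of the minima $s_l$ is $\ll e^{c_0dKm}$. Each
minimum is $\gg1$, since the $w_a\gamma_a^{-m}$ are algebraic integers. So along
a subsequence $s_l=e^{(\ell_l+o(1))m}$, with
$$0\le\ell_1\le\dots\le\ell_R,\qquad\sum_l\ell_l\le c_0dK .$$
Let $r$ be the number of $l$ with $\ell_l\le\delta/4$. Then
\begin{equation}\label{codim}
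R-r\le4c_0dK/\delta .
\end{equation}
If $r=0$, this gives $n\le1+4c_0K/\delta$, and we are done. Suppose $r\ge1$.

Call a set of $r$ independent vectors attaining the first $r$ minima a set of
\emph{short} vectors. Along a further subsequence, they span a fixed
$\Q$-subspace $W\subset F^n$. This is trivial if $r=R$, and otherwise it follows
from Theorem~\ref{thm:schmidt}, since $\ell_r<\ell_{r+1}$. For the same reason,
given a constant $C'$, every $w\in\Lambda$ with $|w|_m\le C's_r$ lies in $W$ once
$m$ is large. Put
$$Z=\Big\{z\in F^n:\ \sum_az_aw_a=0\text{ for all }w\in W\Big\}.$$
This is an $F$-subspace containing $(1,\dots,1)$. By \eqref{codim},
$$\dim_FZ\le n-r/d\le1+4c_0K/\delta .$$

We claim that $Z$ is closed under coordinatewise multiplication. Fix
$z\in Z\cap\OO^n$. If $w$ is short, then $zw\in\Lambda$ by the definition of $Z$,
and $|zw|_m\ll_zs_r$. Hence $zw\in W$ for large $m$. As the short vectors span
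$W$, we get $zW\subset W$. This implies $zz'\in Z$ for all $z'\in Z$, and proves
the claim. So $Z$ contains all powers of each of its elements. By Vandermonde's
determinant, an element of $Z$ has at most $\dim_FZ$ distinct coordinates.

It remains to check that $(x_1,\dots,x_n)\in Z$. Let $w$ be short. Since
$\sum_aw_a=0$ and the $x_a$ are congruent modulo $\OO$, the number
$$\sum_aw_ax_a=\sum_a(w_a\gamma_a^{-m})\,y_a$$
is an algebraic integer. As $m\le3\log N$, all its conjugates are
$\ll e^{(\delta/4-\delta/3+o(1))m}$. So it vanishes for large $N$, as required.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} S. Bhakta and I. E. Shparlinski, \emph{On quantum ergodicity for
higher dimensional cat maps modulo prime powers}, arXiv:2507.00325.

\bibitem{BDB1} F. Bonechi and S. De Bi\`evre, \emph{Exponential mixing and
$|\ln\hbar|$ time scales in quantized hyperbolic maps on the torus}, Comm. Math.
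Phys. 211 (2000).

\bibitem{BDB2} F. Bonechi and S. De Bi\`evre, \emph{Controlling strong scarring
for quantized ergodic toral automorphisms}, Duke Math. J. 117 (2003).

\bibitem{Bourgain} J. Bourgain, \emph{A remark on quantum ergodicity for CAT
maps}, in Geometric Aspects of Functional Analysis, Lecture Notes in Math. 1910,
Springer, 2007.

\bibitem{BCZ} Y. Bugeaud, P. Corvaja and U. Zannier, \emph{An upper bound for the
G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. 243 (2003).

\bibitem{Cassels} J. W. S. Cassels, \emph{An Introduction to the Geometry of
Numbers}, Springer, 1959.

\bibitem{CRZ} P. Corvaja, Z. Rudnick and U. Zannier, \emph{A lower bound for
periods of matrices}, Comm. Math. Phys. 252 (2004).

\bibitem{DJ} S. Dyatlov and M. J\'ez\'equel, \emph{Semiclassical measures for
higher dimensional quantum cat maps}, arXiv:2108.10463.

\bibitem{EF} J.-H. Evertse and R. G. Ferretti, \emph{A further improvement of the
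Quantitative Subspace Theorem}, Ann. of Math. 177 (2013).

\bibitem{FN} F. Faure and S. Nonnenmacher, \emph{On the maximal scarring for
quantum cat map eigenstates}, Comm. Math. Phys. 245 (2004).

\bibitem{FNB} F. Faure, S. Nonnenmacher and S. De Bi\`evre, \emph{Scarred
eigenstates for quantum cat maps of minimal periods}, Comm. Math. Phys. 239
(2003).

\bibitem{HB} J. H. Hannay and M. V. Berry, \emph{Quantization of linear maps on a
torus -- Fresnel diffraction by a periodic grating}, Physica D 1 (1980).

\bibitem{Kelmer} D. Kelmer, \emph{Arithmetic quantum unique ergodicity for
symplectic linear maps of the multidimensional torus}, Ann. of Math. 171 (2010).

\bibitem{Kim} E. Kim, \emph{Characterizing the support of semiclassical measures
for higher-dimensional cat maps}, with an appendix by T. C. Anderson and R. J.
Lemke Oliver, arXiv:2410.13449.

\bibitem{KORS} P. Kurlberg, A. Ostafe, Z. Rudnick and I. E. Shparlinski, \emph{On
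quantum ergodicity for higher dimensional cat maps}, arXiv:2411.05997.

\bibitem{KRR} P. Kurlberg, L. Rosenzweig and Z. Rudnick, \emph{Matrix elements for
the quantum cat map: fluctuations in short windows}, Nonlinearity 20 (2007).

\bibitem{KR1} P. Kurlberg and Z. Rudnick, \emph{Hecke theory and equidistribution
for the quantization of linear maps of the torus}, Duke Math. J. 103 (2000).

\bibitem{KR2} P. Kurlberg and Z. Rudnick, \emph{On quantum ergodicity for linear
maps of the torus}, Comm. Math. Phys. 222 (2001).

\bibitem{Levin} A. Levin, \emph{Greatest common divisors and Vojta's conjecture
for blowups of algebraic tori}, Invent. Math. 215 (2019).

\bibitem{Riviere} G. Rivi\`ere, \emph{Entropy of semiclassical measures for
symplectic linear maps of the multidimensional torus}, Int. Math. Res. Not.
(2011).

\bibitem{RW} G. Rivi\`ere and L. L. Wolf, \emph{On the Lebesgue component of
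semiclassical measures for abelian quantum actions}, arXiv:2505.16472.

\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of
arithmetic hyperbolic manifolds}, Comm. Math. Phys. 161 (1994).

\bibitem{Ruzsa} I. Z. Ruzsa, \emph{Generalized arithmetical progressions and
sumsets}, Acta Math. Hungar. 65 (1994).

\bibitem{Sanders} T. Sanders, \emph{On a nonabelian Balog--Szemer\'edi-type
lemma}, J. Aust. Math. Soc. 89 (2010).

\bibitem{Schmidt} W. M. Schmidt, \emph{Diophantine Approximation}, Lecture Notes
in Math. 785, Springer, 1980.

\bibitem{Sz} E. Szemer\'edi, \emph{On sets of integers containing no $k$ elements
in arithmetic progression}, Acta Arith. 27 (1975).

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University
Press, 2006.

\bibitem{Varju} P. P. Varj\'u, \emph{On the multiplicative group generated by two
primes in $\mathbf Z/Q\mathbf Z$}, arXiv:2104.04367.

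\end{thebibliography}

\end{document}
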